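# First-order transitions of the random-cluster model for all q > 2 in a fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mean-field theory predicts that the random-cluster model has a first-order transition exactly when its cluster weight $q$ exceeds $2$. We show that there is an absolute constant $d_0$ such that the nearest-neighbor model on $\mathbb Z^d$, $d\ge d_0$, has a first-order transition for every real $q>2$. The dimension does not depend on $q$, so arbitrarily weak transitions are included. For $q$ close to $2$ the conclusion holds in every dimension $d\ge8$, and the percolation probability jumps by at least the mean-field amount $q-2$, up to logarithms. Reflection positivity fails for non-integer $q$. We replace it by a form of Gaussian domination derived from the FKG inequality.

## 1. Introduction

### 1.1 Motivation and outline

The order of a phase transition is usually predicted by a mean-field calculation. The prediction is expected to be right above an upper critical dimension, however weak the predicted discontinuity may be. The standard test case is the random-cluster model. On the complete graph its transition is first order precisely for $q>2$ [BGJ]. On $\mathbb Z^d$ it is conjectured to be first order above a threshold $Q(d)$, with $Q(d)=2$ for all $d\ge6$; see [Gr, Sections 5.3 and 6.4].

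In the plane the threshold is $4$ [DST, DGHMT]. For $d\ge3$, continuity is known at $q=2$ [ADS], and a recent preprint [Pre] proves it for $1<q<2$. First-order transitions are known for $q$ very large depending on $d$ [KSh, LMMRS]. Biskup and Chayes [BC] obtained them for each integer $q\ge3$ when $d$ is large depending on $q$.

The method of [BC] has two restrictions. It needs reflection positivity, which fails for non-integer $q$ [Bi]. It also needs the mean-field free-energy barrier to exceed an error of order $1/d$. The barrier is of order $(q-2)^4$, so this comparison cannot reach the threshold $q=2$ in a fixed dimension. There the transition takes place inside the critical region of the Ising model.

This paper removes both restrictions. The rest of Section 1 defines the model and states the general results. Section 2 gives quantitative statements for three ranges of $q$ and says what remains open. Sections 3 and 4 contain the corresponding proofs.

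### 1.2 The model of interest

Let $q\ge2$ and $0<p<1$, and put
$$\varepsilon=q-2,\qquad v=\frac p{1-p},\qquad \beta=\log(1+v),\qquad K=\beta/2 .$$
On a finite graph, the random-cluster measure gives a set $\omega$ of open edges the weight $v^{|\omega|}q^{k(\omega)}$, where $k(\omega)$ counts clusters. For finite $X\subset\mathbb Z^d$, let $Z_q(X)$ be the total weight on the induced graph, and $e(X)$ the number of its edges.

We write $\phi^0_p$ and $\phi^1_p$ for the free and wired measures on $\mathbb Z^d$, and set
$$\theta^0(p)=\phi^0_p(0\leftrightarrow\infty),\qquad \theta=\theta(p)=\phi^1_p(0\leftrightarrow\infty).$$
The model has a *first-order transition* at $p$ if $\phi_p^0\ne\phi_p^1$. Equivalently, the free energy is not differentiable at $p$ [Gr, Theorem 4.63].

We use the standard facts in [Gr, Chapters 3–5]: the FKG and comparison inequalities, the DLR property, mixing, uniqueness of the infinite cluster, and right-continuity of $\theta$.

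Sample $\omega$ from $\phi^1_p$. Let $C_x$ be the cluster of $x$ and $A$ the infinite cluster, possibly empty. Give $A$ the color $+1$. Give the finite clusters, independently, the colors $+1,-1,0$ with probabilities $1/q,\,1/q,\,\varepsilon/q$. Call the joint law $P$ and the color at $x$ $\sigma_x$. Sites of color $+1$ are *red*. Set
$$n_x=1\{\sigma_x=1\},\qquad S=\{x:\sigma_x\neq0\}.$$

In a wired box $\Lambda$ the same construction gives a law $P_\Lambda$, where now $A$ is the cluster of $\Lambda^c$. Under the monotone coupling, $(\omega,A,\sigma)$ converges locally as $\Lambda\uparrow\mathbb Z^d$. Under $P_\Lambda$ and given $S$, the field $\sigma$ is an Ising model on $S$ with coupling $K$ and plus boundary condition. We put
$$\psi_x=E_\Lambda[\sigma_x\mid S]=P_\Lambda(x\in A\mid S),\qquad \Gamma(x,y)=\operatorname{Cov}_\Lambda(\sigma_x,\sigma_y\mid S)\ge0 .$$

Finally, mark each site independently with probability $1-e^{-h}$. A cluster, and each of its sites, is *active* if the cluster is infinite or contains a mark. Write $x\bowtie y$ if $x$ and $y$ lie in distinct active clusters. Define
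$$\theta_h=P(0\text{ is active}),\qquad u_h=\theta_h-\theta,\qquad J_h=p\sum_{y\sim0}P(0\bowtie y).$$

### 1.3 The mean-field picture

On the complete graph with $p=\lambda/N$, the density of the giant cluster solves
$$e^{-\lambda\theta}=\frac{1-\theta}{1+(q-1)\theta}.$$
For $q>2$ the small positive solutions are unstable, and $\theta$ jumps from $0$ to $(q-2)/(q-1)$.

The following heuristic for the instability guides the proof. An ordered Ising model with small magnetization $\theta$ has susceptibility of order $\theta^{-2}$, while its finite clusters have mean size only of order $\theta^{-1}$. When a third color of weight $\varepsilon$ is present, the first quantity is at most $4/\varepsilon$ times the second (Lemma 3.3). So a positive $\theta$ cannot be much smaller than $\varepsilon$.

The idea of treating two colors as an Ising system comes from the analysis of the mean-field functional in [BC, Section 4.2], which follows [KS]. Here it is applied to the lattice model itself.

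### 1.4 Main results

**Main Theorem.**

1. *There is $d_0<\infty$ such that, for all $d\ge d_0$ and all real $q>2$, the random-cluster model on $\mathbb Z^d$ has a first-order transition.*
2. *For every $d\ge8$ there is $\varepsilon_d>0$ such that the same holds for all $q\in(2,2+\varepsilon_d)$.*

The first ingredient is a special case of the Gaussian domination bound of [FSS], which turns out not to need reflection positivity.

**Theorem 1.1.** *Let $q\ge2$ be real. If $w\ge0$ is summable and supported on a hyperplane $\{x_i=t\}$, then for all real $\lambda$,*
$$E\exp\Big\{\lambda\sum_xw(x)(n_x-n_{x+e_i})\Big\}\le\exp\Big\{\frac{\lambda^2\|w\|_2^2}{2\beta}\Big\}.$$

The second ingredient makes Section 1.3 rigorous. Its hypotheses say that the Ising magnetization on $S$ is evenly spread and that large clusters touch each other often.

**Key Estimate.** *Fix $Q\ge3$. Let $d\ge4$, $2<q\le Q$, $K\le Q/d$ and $0<\theta\le1/(10d)$. Put $\eta=\theta^{3d+2}$. Suppose that $B,L\ge1$ satisfy*

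- (a) $\displaystyle\limsup_{\Lambda\uparrow\mathbb Z^d}P_\Lambda(\psi_x>B\theta)\le\eta$ *for all $x$;*
- (b) $u_h\theta_h\le LJ_h+\eta$ *for all $h\in(0,1]$.*

*Then, with $c>0$ depending only on $Q$,*
$$\theta\log^2(1/\theta)\ge\frac{c\,\varepsilon}{d^2B^3L^2}.\tag{1.1}$$

## 2. Results for specific ranges of q

Call an interval $[\theta_-,\theta_+]\subset(0,1)$ with $\theta_-<\theta_+$ *forbidden* if it contains $\theta(p)$ for no $p$.

**Theorem 2.1 (Near the Ising point).** *Let $d\ge8$, let $\varepsilon=q-2>0$ be small enough depending on $d$, and put $M=\log(1/\varepsilon)$. Then $[\varepsilon^{(d-3)/4}M^2,\ \varepsilon M^{-15}]$ is forbidden.*

**Theorem 2.2 (Bounded $q$).** *For each $Q\ge3$ there is $d_1(Q)$ with the following property. If $d\ge d_1(Q)$ and $2<q\le Q$, then $[\alpha^8,\alpha^6]$ is forbidden, where $\alpha=\min\{\varepsilon,1\}/d$.*

**Theorem 2.3 (Large $q$).** *There is an absolute constant $Q_0\ge3$ such that $[\frac14,\frac34]$ is forbidden whenever $d\ge4$ and $q\ge Q_0$.*

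**Proposition 2.4.** *Let $d\ge4$ and let $[\theta_-,\theta_+]$ be forbidden. Then there is $p_{\rm t}\in(0,1)$ with*
$$\theta^0(p_{\rm t})\le\theta_-<\theta_+\le\theta(p_{\rm t}).$$

The Main Theorem follows, with $d_0=\max\{4,d_1(Q_0)\}$.

These results leave part of the conjecture open. As in [BC], we show that the order parameter is very small below $p_{\rm t}$, but not that it vanishes there. Thus we do not identify $p_{\rm t}$ with the percolation threshold. We have not computed $d_0$. For $8\le d<d_0$ an intermediate range of $q$ is not covered, and Theorem 2.1 does not reach $d=6,7$.

## 3. Proofs of the general bounds

### 3.1 Gaussian domination

The first lemma is the FKG property of the fuzzy Potts model; see [Hä, KW].

**Lemma 3.1.** *For $s\ge1$, the ratio $Z_s(X\cup\{x\})/Z_s(X)$ is increasing in $X\not\ni x$. That is, $\log Z_s$ is supermodular.*

*Proof.* The ratio equals $s$ divided by the probability that $x$ is isolated in the free measure on $X\cup\{x\}$. This probability decreases when the graph grows. ∎

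*Proof of Theorem 1.1.* By approximation we may take $w$ finitely supported and work with $P_\Lambda$, where $\Lambda$ is symmetric under reflection in $\{x_i=t+\frac12\}$. After summing over $\omega$, the red set $R\subset\Lambda$ has weight
$$e^{\beta e(R)}Z_{q-1}(\Lambda\setminus R),$$
times a field acting on the boundary sites.

For $x\in\Lambda$ with $x_i=t$, let
$$z_x=n_x+n_{x+e_i}+\beta^{-1/2}g_x,$$
where the $g_x$ are independent standard Gaussians. The density of $z_x$ given $n$ contains the factor $e^{-\beta n_xn_{x+e_i}}$, which cancels the coupling on that edge. Its other factors act on $n$ as equal fields at $x$ and $x+e_i$. So, given $z$, the law of $n$ is reflection invariant. By Lemma 3.1 it also satisfies the FKG lattice condition.

Put
$$X=\sum w(x)n_x,\qquad X'=\sum w(x)n_{x+e_i},\qquad Y=\sum w(x)z_x .$$
By symmetry, $E[e^{\lambda X}\mid z]=E[e^{\lambda X'}\mid z]=:a(\lambda)$. The FKG inequality gives
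$$E[e^{\lambda(X-X')}\mid z]\le a(\lambda)a(-\lambda),\qquad a(\pm\lambda)^2\le E[e^{\pm\lambda(X+X')}\mid z].$$
Since $Y$ is a function of $z$, the inequality of arithmetic and geometric means yields
$$a(\lambda)a(-\lambda)\le E[\cosh\lambda(X+X'-Y)\mid z].$$
Now take expectations. The variable $X+X'-Y$ is centered Gaussian with variance $\|w\|_2^2/\beta$. ∎

Let $[X]$ be the least $s$ such that $Ee^{\lambda X}\le e^{\lambda^2s^2/2}$ for all $\lambda$. This is a norm by Hölder's inequality, and conditional expectation does not increase it.

For a probability $w$ on $\mathbb Z^d$, write $n(w)=\sum w(x)n_x$, and let $\bar n=En_0$. Let $\mathcal E_w(t)$ be the event that $|w(A)-\theta|>t$ or that $w(C)>t$ for some finite cluster $C$.

**Lemma 3.2.** *Let $4\le k\le d$, $a\ge1$ and $1\le\ell\le\rho$. Suppose $\|w\|_\infty\le a\ell^{-k}$ and $\sum_x w(x)x_i^2\le a\rho^2$ for $i\le k$. Then*
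$$[n(w)-\bar n]\le s:=C(k,a)\,\beta^{-1/2}\rho^{1/2}\ell^{1-k/2}.\tag{3.1}$$
*Moreover, $[w(A)-\theta]\le2s$ and*
$$P(\mathcal E_w(t))\le4q\,e^{-t^2/(8s^2)}.\tag{3.2}$$

*Proof.* Let $w_j$ be the convolution of $w$ with the uniform law on $[0,2^j)^k\times\{0\}$. Then $\|w_j\|_\infty\le a(\ell\vee2^j)^{-k}$.

For $i\le k$ and $r=\rho\vee2^j$, the Cauchy–Schwarz inequality with weights $r^2+t^2$ gives
$$\sum_tw_j(\{x_i=t\})^{1/2}\le Cr^{1/2}.$$
Apply Theorem 1.1 on each hyperplane and add the results. A unit translation of $w_j$ in direction $i$ thus changes $n(w_j)$ by a variable of norm at most
$$C\beta^{-1/2}(\ell\vee2^j)^{-k/2}(\rho\vee2^j)^{1/2}.$$

The law $w_{j+1}$ is an average of translates of $w_j$ by at most $k2^j$ such steps. As $k\ge4$, summing over $j$ gives $[n(w)-n(w_j)]\le s$ for all $j$. By mixing, $n(w_j)\to\bar n$ in probability, so Fatou's lemma proves (3.1).

The bound on $w(A)$ follows from
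$$E[n(w)-\bar n\mid\omega]=(1-1/q)(w(A)-\theta).$$
Suppose next that a finite cluster $C$ has $w(C)>t$. Given $\omega$ and the other colors, one of the alternatives "$C$ is red" and "$C$ is not red" makes $|n(w)-\bar n|>t/2$. Each has probability at least $1/q$. Chernoff's bound now gives (3.2). ∎

*Proof of Proposition 2.4.* Let $p_{\rm t}=\inf\{p:\theta(p)>\theta_+\}\in(0,1)$. Then $\theta(p_{\rm t})\ge\theta_+$, and $\theta(p)<\theta_-$ for $p<p_{\rm t}$.

Let $w$ be uniform on a four-dimensional cube of side $\ell$. Computing the variance of $n(w)$ by conditioning on $\omega$, and using (3.1), we get
$$\sum_{x,y}w(x)w(y)\phi^1_p(x\leftrightarrow y)\le\theta(p)^2+\frac{q^2}{q-1}\operatorname{Var}n(w)\le\theta(p)^2+\frac{Cq}{\beta\ell}.$$
The quantity $\phi^0_p(x\leftrightarrow y)$ is at most $\phi^1_p(x\leftrightarrow y)$ and is left-continuous in $p$. By FKG and uniqueness of the infinite cluster, it is at least $\theta^0(p)^2$. Let $p\uparrow p_{\rm t}$ and then $\ell\to\infty$. ∎

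### 3.2 The embedded Ising model

**Lemma 3.3.** *For $q>2$ and $T\subset\Lambda$,*
$$\sum_{x,y\in T}E_\Lambda\Gamma(x,y)\le\frac4\varepsilon\sum_{x\in T}E_\Lambda\big[|C_x\cap T|;\ x\notin A\big].$$

*Proof.* Let
$$\zeta_x=1\{\sigma_x=-1\}-\varepsilon^{-1}1\{\sigma_x=0\}.$$
This vanishes on $A$. Given $\omega$, its values on the other clusters are independent and centered, with variance $(q-1)/(q\varepsilon)\le1/\varepsilon$. So $4\operatorname{Var}(\sum_T\zeta_x)$ is at most the right-hand side.

Given $S$, the variable $\zeta_x$ equals $-\sigma_x/2$ plus a constant. So the left-hand side equals $4E_\Lambda\operatorname{Var}(\sum_T\zeta_x\mid S)$, which is at most $4\operatorname{Var}(\sum_T\zeta_x)$. ∎

The next two lemmas use random currents and the switching lemma [Ai], including its version for a subgraph [ADS, Lemma 2.2]. The first is a known variant of the Simon–Lieb inequality [Si, Li].

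**Lemma 3.4.** *For an Ising model with couplings $I=I^0+I^1$, where $I^0,I^1\ge0$,*
$$\langle\sigma_x\sigma_y\rangle_I\le\langle\sigma_x\sigma_y\rangle_{I^0}+\sum_{(a,b)}\langle\sigma_x\sigma_a\rangle_{I^0}\,I^1_{ab}\,\langle\sigma_b\sigma_y\rangle_I .\tag{3.3}$$
*In particular, if $x\in V$ and $y\notin V$, and $\langle\cdot\rangle_V$ is the free state on $V$, then*
$$\langle\sigma_x\sigma_y\rangle\le\sum_{a\in V,\,b\notin V}\langle\sigma_x\sigma_a\rangle_V\,I_{ab}\,\langle\sigma_b\sigma_y\rangle.\tag{3.4}$$

*Proof.* Put $I^0$ and $I^1$ on parallel edges. Take a current with sources $x,y$ on all edges, and a sourceless current on the $I^0$-edges. By switching, $\langle\sigma_x\sigma_y\rangle_I-\langle\sigma_x\sigma_y\rangle_{I^0}$ is the normalized weight of the pairs whose sum does not join $x$ to $y$ through $I^0$-edges.

For such a pair, parity forces a nonzero current on some $I^1$-edge $(a,b)$ leaving the $I^0$-cluster of $x$. Remove one unit of this current, at the cost of a factor at most $I^1_{ab}$. Switching the sources $x,a$ then gives the corresponding term of (3.3).

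For (3.4), let $I^1$ consist of the couplings leaving $V$. ∎

The second is a local version, for inhomogeneous graphs, of the inequality of Aizenman, Barsky and Fernández [ABF].

**Lemma 3.5.** *Let $B_r$ be the $\ell^1$-ball of radius $r$ around $x$. If $B_{R+1}\subset\Lambda$ and $\psi\le\Psi$ on $B_{R+1}$, then*
$$\psi_x\le\Psi^3+2dK\Big(\Psi^3+\frac\Psi R\Big)\sum_{y\in B_R}\Gamma(x,y).$$

*Proof.* We may assume $x\in S$. Work on the graph $S$, with $\Lambda^c$ contracted to a vertex $\mathfrak g$. Let $\mathbf P^{xy}$ be the weight on pairs of currents with sources $\{x\}\triangle\{y\}$ and $\emptyset$, divided by the squared partition function. Let $\mathbf P$ be the corresponding sourceless probability measure.

Let $V$ be the set of vertices not joined to $\mathfrak g$ by the sum of the two currents. Switching gives
$$\mathbf P(x\notin V)=\psi_x^2,\qquad\mathbf P^{xy}(x\in V)=\Gamma(x,y).$$
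Set $\langle\sigma_x\sigma_y\rangle_V=0$ unless $x,y\in V$. Conditioning on $V$ gives, for $z\in S$,
$$\mathbf E\langle\sigma_x\sigma_y\rangle_V=\Gamma(x,y),$$
$$\mathbf E\big[\langle\sigma_x\sigma_y\rangle_V;\,z\notin V\big]=\mathbf P^{xy}(x\in V,\,z\notin V)\le\Gamma(x,y)\psi_z^2 .$$
For the last inequality, condition on the current cluster of $x$. Outside it both currents are sourceless. So they join $z$ to $\mathfrak g$ with probability equal to the squared magnetization in the remaining graph, which is at most $\psi_z^2$ by Griffiths' inequality.

On $\{x\in V\}$, inequality (3.4) for the set $V\cap B_r$ gives
$$\psi_x\le K\sum_{y\in B_r}\sum_{z\sim y}\langle\sigma_x\sigma_y\rangle_V\,\psi_z\,\big(1\{z\notin V\}+1\{z\notin B_r\}\big).$$
Take the $\mathbf P$-expectation and average over $r=1,\dots,R$. Each pair $(y,z)$ leaves $B_r$ for at most one $r$. The event $\{x\notin V\}$ contributes $\psi_x^3$. ∎

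### 3.3 Contacts between clusters

From here through Section 4.3, we have $q\le Q$ and $K\le Q/d$, and constants may depend on $Q$. For $N$ a power of two, put
$$b(N)=Nu_{1/N}\theta_{1/N}.$$

The upper bound on $J_h$ is a version of Hutchcroft's two-ghost inequality in a random environment [Hu], which rests on the method of Aizenman, Kesten and Newman [AKN].

**Lemma 3.6.** *We have*
$$J_{1/N}\le C\sum_{m=1,2,4,\dots}\frac{\sqrt{b(m)}}{\max\{N,m\}}.$$

*Proof.* Given $n$, the edges with two red endpoints are open independently with probability $p$. For such an edge $e=xy$, let $N_e$ be the number of finite active clusters touching it. Let $F_e$ be the event that $C_x\cup C_y$ is finite and contains a mark.

The event $F_e$ does not depend on $\omega_e$. If $e$ is closed, then $1\{x\bowtie y\}=N_e-1_{F_e}$. If $e$ is open, then $N_e=1_{F_e}$. Hence
$$p\,P(x\bowtie y\mid n)=E[(p-\omega_e)N_e\mid n].$$

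Given $\omega$, both endpoints of an edge are red with probability at least $q^{-2}$. Mass transport therefore gives
$$J_h\le2q^2\,E\Big[|Y|\,\frac{1-e^{-h|C_0|}}{|C_0|};\ C_0\text{ finite and red}\Big],$$
where $Y=\sum(p-\omega_e)$, summed over the red–red edges touching $C_0$.

Explore $C_0$ one edge at a time, given $n$. Then $Y$ is the final value of a martingale with at most $2d|C_0|$ steps, each of variance at most $p$. Stop it after $4dm$ steps. The Cauchy–Schwarz inequality gives
$$E\big[|Y|;\,m\le|C_0|<2m,\ C_0\text{ red}\big]^2\le P(m\le|C_0|<2m)\cdot2dp\,E\big[|C_0|\wedge2m\big].$$
The probability is at most $Cu_{1/m}$, the last expectation is at most $Cm\theta_{1/m}$, and $dp\le2Q$. So the right-hand side is at most $Cb(m)$. Now sum over $m$. ∎

The lower bound on $J_h$ comes from comparison with an Ising model of smaller coupling $K_0$. Let $G(x,y)=G(y-x)$ be its free two-point function on $\mathbb Z^d$, and $G_V$ the one on $V$. For $\delta\in(0,\frac12]$, call $K_0$ *$\delta$-admissible* if
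$$\tanh K_0\le(1-\delta)^2\frac v{v+q}.$$

**Lemma 3.7.** *Let $K_0$ be $\delta$-admissible. Let $F,F'$ be random sets of active sites, jointly stationary with $\omega$ and the marks. Suppose that, for all sites $a$ and all clusters $C$,*
$$\sum_{x\in F\cap C}G(a,x)\le U,\qquad\sum_{y\in F'}G(a,y)\le U .$$
*Then*
$$\sum_yG(y)\,P(0\in F,\ y\in F',\ 0\bowtie y)\le CU^2\delta^{-1}J_h .$$

*Proof.* Let $W$ be the set of inactive sites, and suppose $x\bowtie y$. Apply (3.4) to $G(x,y)$ with $V=C_x\cup W$. When the exit edge starts at a site $b'\in W$, apply (3.4) again to $G_{C_x\cup W}(b',x)$, with $V=W$. Summing over $y$ gives
$$\sum_{y\in F':\,y\bowtie x}G(x,y)\le U\sum_{a\in C_x}G(x,a)H(a),$$
where
$$H(a)=K_0\sum_{b\sim a}1\{a\bowtie b\}+K_0^2\sum_{a'\sim a}\ \sum_{(b',b):\,b'\sim b}G_W(a',b')\,1\{a\bowtie b\}.$$
Here $G_W(a',b')=0$ unless $a',b'\in W$. By mass transport, the left-hand side in the lemma is at most $U^2EH(0)$.

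We have $K_0\le K\le\min\{v/2,Cp\}$. It is therefore enough to prove, for $a'\sim0$, that
$$\sum_{(b',b)}E\big[G_W(a',b');\,0\bowtie b\big]\le\frac q{v\delta}\,P(0\bowtie a').\tag{3.5}$$

*Thinning.* Delete each open edge independently with probability $\delta$. On any finite graph, with any boundary condition, the thinned configuration dominates the free FK-Ising model with coupling $K_0$. To see this, couple the two heat-bath dynamics, resampling the deletion of an edge whenever it is updated. The order is preserved because admissibility implies
$$\tanh K_0\le(1-\delta)\frac v{v+q},\qquad 1-e^{-2K_0}\le(1-\delta)p .$$

Changing finitely many edges inside $W$ changes neither $W$ nor the active clusters. We may thus apply the DLR property on $W$ intersected with a box, and let the box grow. Let $N(a',b')$ be the number of open pivotal edges for $a'\leftrightarrow b'$. All of them must survive if the connection is to survive the thinning. So each term of (3.5) is at most
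$$E\big[(1-\delta)^{N(a',b')};\ a'\in W,\ a'\leftrightarrow b',\ 0\bowtie b\big].$$

*Opening one edge.* On this event, open $b'b$. This joins two clusters and so multiplies the probability by $v/q$. In the new configuration $0\bowtie a'$, and $b'b$ is pivotal for $a'$ being active.

Such pivotal edges are linearly ordered along a path from $a'$ to a mark or to infinity, and exactly $N(a',b')$ of them precede $b'b$. So the new configuration and the value of $N$ determine $(b',b)$. Summing $(1-\delta)^N$ over $N\ge0$ proves (3.5). ∎

### 3.4 Proof of the Key Estimate

Let $N$ be a power of two in $[\frac12\theta^{-3d},\theta^{-3d}]$, and put $b_*=\max_{m\le N}b(m)$. For $m>N$, monotonicity in $h$ gives $b(m)\le(m/N)b_*$. Hypothesis (b) and Lemma 3.6 then imply
$$b_*\le CL\sqrt{b_*}\,\log N+N\eta .$$
As $N\eta\le1$, we obtain $b_*\le CL^2\log^2N$. Hence
$$\chi_{\rm f}:=E\big[|C_0|\wedge N;\ 0\notin A\big]\le2Nu_{1/N}\le\frac{2b_*}\theta\le\frac{CL^2d^2\log^2(1/\theta)}\theta.\tag{3.6}$$

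Let $R=\lceil\theta^{-2}\rceil$ and let $T$ be a cube of side $4dR$. Then $|T|\le N$. At least a third of the sites of $T$ have their ball of radius $R+1$ inside $T$. By (a), we have $\psi\le B\theta$ throughout $T$, except on an event of limiting probability at most $\theta^2$.

Apply Lemma 3.5 at these sites and take expectations. Then sum over the sites, use Lemma 3.3, and let $\Lambda\uparrow\mathbb Z^d$. Since $E_\Lambda\psi_x\to\theta$, we get
$$\theta-\theta^2\le B^3\theta^3\big(1+C\chi_{\rm f}/\varepsilon\big).$$
Together with (3.6), this is (1.1). ∎

## 4. Proofs for specific ranges of q

### 4.1 General considerations

Let $K_c$ be the critical Ising coupling and $D$ the step law of simple random walk. For $K_0<K_c$, let $\chi=\sum_xG(x)$. This is finite and diverges as $K_0\uparrow K_c$ [ABF, Si]. We use four further facts about the nearest-neighbor Ising model.

- **(I1)** [FSS] For $d\ge3$ we have $1/(2d)\le K_c\le1/d$. For $K_0<K_c$,
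$$0\le\widehat G(\xi)\le\Big(2K_0\sum_i(1-\cos\xi_i)\Big)^{-1}.$$
- **(I2)** [MMS] If $|y|_1\le|x|_\infty$, then $G(x)\le G(y)$.
- **(I3)** [DT, Theorem 2.1] At a coupling $K'>K_c$, the spontaneous magnetization is at least $(1-K_c^2/K'^2)^{1/2}$.
- **(I4)** [DP, Section 1.2] Let $d\ge5$, $K_c/2\le K_0<K_c$ and $r=(K_c-K_0)^{-1/2}$. With constants depending on $d$,
$$G(x)\le C(1+|x|)^{2-d}e^{-c|x|/r},$$
and $G(x)\ge c(1+|x|)^{2-d}$ for $|x|\le cr$.

The measure $\phi^1_p$ lies below the wired FK-Ising measure with the same $v$. It lies above the one with $v$ replaced by $2v/q$, whose coupling is at least $2K/q$. By (I3), the condition $0<\theta\le\frac12$ therefore implies
$$K_c\le K\le\tfrac q2(1+\theta^2)K_c.\tag{4.1}$$
In particular $K\le Q/d$ and $\beta\ge1/d$.

Define $K(\delta)$ by $\tanh K(\delta)=(1-\delta)^3\tanh K_c$, so that $K_c-K(\delta)\asymp\delta/d$. Under (4.1) we have $v/(v+q)\ge(2/q)\tanh K_c$. Hence $K(\delta)$ is $\delta$-admissible for $\varepsilon\le\delta\le\frac12$.

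Now assume $0<\theta\le1/(10d)$ and put $\eta=\theta^{3d+2}$. Call a probability $w$ *regular* if $P(\mathcal E_w(\theta/2))\le\theta\eta$.

**Lemma 4.1.** *Let $0\le K_0<K_c$.*

1. *If $(G*D/\chi)^{*m}$ is regular, then (a) holds with $B=3\max\{1,\lambda\}^m$, where $\lambda=2d(K-K_0)\chi$.*
2. *If $K_0$ is $\delta$-admissible and some regular $w$ satisfies $w\le L_0G$, then (b) holds with $L=CL_0\chi^2/\delta$.*

*Proof.* (1) Apply (3.3) on $S$, with $I^0=K_0$ on the edges inside $\Lambda$. By Griffiths' inequality,
$$\psi\le\lambda\,(G*D/\chi)*\psi+o(1).$$
The error comes from the edges leaving $\Lambda$. It is deterministic and bounded, and it tends to zero pointwise as $\Lambda\uparrow\mathbb Z^d$. Iterating $m$ times, with $w=(G*D/\chi)^{*m}$, we get
$$\psi_x\le\lambda^mE_\Lambda[w(A-x)\mid S]+o(1).$$
By regularity, the event $\{w(A-x)\ge7\theta/4\}$ has limiting probability at most $\theta\eta$. By Markov's inequality, its conditional probability given $S$ exceeds $\theta$ with limiting probability at most $\eta$. Otherwise the conditional expectation above is at most $11\theta/4$.

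(2) Let $\Sigma=\sum_yw(y)P(0\bowtie y)$. Taking $C_0$ finite and $y\in A$ gives
$$\Sigma\ge\tfrac\theta2(u_h-\theta\eta).$$
By FKG, $0$ and $y$ are both active with probability at least $\theta_h^2$. Subtracting the case $y\in C_0$ gives
$$\Sigma\ge\theta_h^2-\tfrac32\theta\theta_h-\theta\eta .$$
Use the first bound if $\theta_h\le3\theta$, and the second otherwise. In both cases $u_h\theta_h\le6\Sigma+\eta$. Now apply Lemma 3.7 with $U=\chi$, taking $F=F'$ to be the set of all active sites. ∎

### 4.2 Near the Ising point

*Proof of Theorem 2.1.* In this proof $Q=3$, and constants depend on $d$. Suppose that $\theta$ lies in the stated interval. Then $\log(1/\theta)\le dM$.

For $r$ a power of two, let $\delta_r=\kappa r^{-2}$, and let $G_r$ be the two-point function at coupling $K(\delta_r)$. Fix $\kappa$ so small that (I4) applies and gives
$$G_r(x)\ge cr^{2-d}\qquad\text{for }|x|_\infty\le r.\tag{4.2}$$
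Let $\ell$ be the largest power of two with $\delta_\ell\ge\varepsilon$. Then $\ell\asymp\varepsilon^{-1/2}$, and Lemma 3.7 applies at every scale $r\le\ell$.

*Condition (a).* Take $K_0=K(\delta_\ell)$. By (I4) and (4.1), we have $\chi\asymp\ell^2$ and $\lambda\le C$. The law $w=(G_\ell*D/\chi)^{*d}$ has second moment at most $C\ell^2$. By (I1),
$$\|w\|_\infty\le C\int\min\{1,(\ell|\xi|)^{-2}\}^d\,d\xi\le C\ell^{-d}.$$
So Lemma 3.2 applies with $k=d$ and $s\le C\ell^{(3-d)/2}\le C\theta/M^2$. Thus $w$ is regular, and (a) holds with $B=C$.

*Good tiles.* Tile $\mathbb Z^d$ by cubes of side $\ell$, with an independent uniform shift, and subdivide the tiles dyadically. Call a tile *good* if $\mathcal E_w(Mr^{(3-d)/2})$ fails whenever $w$ is uniform on one of its dyadic subcubes, of any side $r\le\ell$. By (3.2), a tile is bad with probability at most $C\ell^de^{-cM^2}\le\theta\eta$.

We have $\theta\le\ell^{-2}$ and $(d+3)/2\le d-2$. Therefore, in a good tile:

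- each cluster has at most $2Mr^{d-2}$ sites in each dyadic cube of side $r$;
- each cluster has at most $2\theta\ell^d$ sites in the tile;
- $A$ has at least $\theta\ell^d/2$ sites in the tile.

Suppose a set has at most $CMr'^{\,d-2}$ sites in each dyadic cube of side $r'$, for all $r'\le r$. Summing (I4) over scales shows that the sum of $G_r(a,\cdot)$ over this set is at most $U=CM^2$, for every $a$.

*Condition (b) when $\theta_h\le10\theta$.* Let $F$ consist of the sites of finite active clusters that lie in good tiles. Let $F'$ be the part of $A$ in good tiles. Lemma 3.7 at scale $\ell$, together with (4.2), gives
$$c\,\ell^2\theta\,(u_h-\theta\eta)\le CU^2\ell^2J_h .$$
Hence $u_h\theta_h\le CM^4J_h+\eta$.

*Condition (b) when $\theta_h>10\theta$.* We split the active sites by scale, as in the proof of Frostman's lemma. Put $t_r=4Mr^{d-2}$ for $r<\ell$, and $t_\ell=4\theta\ell^d$. For $r=1,2,4,\dots,\ell$ in turn, examine each dyadic cube of side $r$ in a good tile. If it contains at least $t_r$ active sites that have not yet been used, put all of them into a set $F_r$.

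Let $\vartheta_r=P(0\in F_r)$. The unused active sites in good tiles have density at most $4\theta$, so
$$\theta_h\le5\theta+\sum_r\vartheta_r.\tag{4.3}$$

By construction, $F_r$ has fewer than $t_{r'}$ sites in each dyadic cube of side $r'<r$. It therefore has at most $CMr^{d-2}$ sites in each dyadic cube of side $r$. So Lemma 3.7 applies at scale $r$, with $F=F'=F_r$ and $U=CM^2$.

A single cluster occupies at most $t_r/2$ sites of an examined cube of side $r$. So for $x\in F_r$, at least half of the sites of $F_r$ in the cube of $x$ lie outside $C_x$. By (4.2) and the Cauchy–Schwarz inequality, the left-hand side in Lemma 3.7 is at least $cr^{2-d}\cdot r^d\vartheta_r^2$. Its right-hand side is $CU^2r^2J_h$. Hence
$$\vartheta_r^2\le CM^4J_h .$$
There are at most $CM$ scales, so (4.3) gives $u_h\theta_h\le\theta_h^2\le CM^6J_h$.

*Conclusion.* Condition (b) holds with $L=CM^6$. The Key Estimate gives $\theta\ge c\varepsilon M^{-14}$. For small $\varepsilon$ this contradicts $\theta\le\varepsilon M^{-15}$. ∎

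### 4.3 Bounded q in high dimension

Here all constants must be independent of $d$, so (I4) cannot be used. We recall Aizenman's susceptibility bound [Ai] and include the argument to show its uniformity.

**Lemma 4.2.** *For $d$ large and $K_c/2\le K_0<K_c$, we have $\frac12\le d(K_c-K_0)\chi\le1$.*

*Proof.* The derivative $d\chi/dK_0$ is the sum of $\langle\sigma_0\sigma_x;\sigma_a\sigma_b\rangle$ over sites $x$ and edges $ab$. Use the current notation of Lemma 3.5, now on $\mathbb Z^d$. Switching, and then conditioning on the current cluster $\mathcal C$ of $a$, gives
$$\frac{d\chi}{dK_0}=\sum_x\sum_{(a,b):\,a\sim b}\mathbf E^{0a}\big[G_{\mathcal C^c}(b,x)\big].$$
This is at most $2d\chi^2$.

For the lower bound, (3.3) gives
$$G(b,x)-G_{\mathcal C^c}(b,x)\le1\{b\in\mathcal C\}G(b,x)+2dK_0\sum_{y\in\mathcal C}(G*D)(y-b)\,G(y,x).$$
Also $\mathbf P^{0a}(y\in\mathcal C)=G(0,y)G(y,a)$, by switching. So the derivative is at least
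$$2d\chi^2\big(1-G(e_1)-2dK_0\,(G*D*G)(e_1)\big).$$

Both subtracted terms are at most $C\|\widehat D\|_2\|\widehat G\|_4^2$. Here $\|\widehat D\|_2=(2d)^{-1/2}$. The norm $\|\widehat G\|_4$ is bounded by (I1), since the average of $(1-\widehat D)^{-4}$ is finite for $d=9$ and nonincreasing in $d$ by Jensen's inequality.

Thus $d\le-(1/\chi)'\le2d$ for large $d$. Integrate from $K_0$ to $K_c$. ∎

*Proof of Theorem 2.2.* Suppose $\alpha^8\le\theta\le\alpha^6$, with $d$ large. We use Lemma 3.2 with $k=100$. Since $d\le1/\alpha$, the bound (3.2) shows that $w$ is regular as soon as $s\le\alpha^9$.

*Case 1: $\varepsilon>d^{-3}$.* For (a), take $K_0=0$ and $w=D^{*200}$. Then $\lambda\le2Q$.

For (b), take $\delta=\frac12$ and $\tanh K_0=(\tanh K_c)/(2Q)$. This coupling is admissible, and $\chi\le(1-2dK_0)^{-1}\le2$. Let $w'$ be uniform on the vectors in $\{0,1\}^d$ with exactly $100$ ones. Then $w'\le CG$, because $G(x)\ge(\tanh K_0)^{|x|_1}$.

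Both laws are bounded by $Cd^{-100}$. Lemma 3.2 with $\ell=\rho=d$ gives $s\le Cd^{-48}\le\alpha^9$. By Lemma 4.1, (a) and (b) hold with $B,L\le C$.

*Case 2: $\varepsilon\le d^{-3}$.* Take $\delta=\varepsilon$ and $K_0=K(\varepsilon)$. Lemma 4.2 and (4.1) give $\chi\asymp1/\varepsilon$ and $\lambda\le C$. Put
$$\ell^2=K_0\chi\asymp\frac1{d\varepsilon}.$$

We first bound the second moment of $G$. Let $g(t)=\sum_{x_1=t}G(x)$. Inequality (3.4) for a half-space gives
$$g(t)\le K_0\,g(j)\,g(t-1-j),\qquad0\le j<t .$$
Summing over $j$ and $t$ gives $\sum_{t>0}tg(t)\le\ell^2\chi$. Doing the same with an extra factor $t=j+(t-1-j)+1$ gives
$$\sum_xx_1^2\,G(x)\le6\ell^4\chi.\tag{4.4}$$

For (a), take $w=(G*D/\chi)^{*k}$. Keeping only $k$ coordinates in (I1) gives
$$\widehat G/\chi\le\min\Big\{1,\ C\ell^{-2}\Big(\sum_{i\le k}\xi_i^2\Big)^{-1}\Big\}.$$
Integrating the $k$-th power shows that $\|w\|_\infty\le C\ell^{-k}$.

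For (b), consider the difference of two independent uniform points of a cube of side $r$ in $\mathbb Z^j$, where $j\ge3$. Its characteristic function $f$ is nonnegative, and $\int f(\xi)|\xi|^{-2}d\xi\le C_jr^{2-j}$. We use this twice, together with (I1).

- With $j=3$, pair this law with the marginal of $G$ on three coordinates. This gives $\sum_{|x|_\infty\le r}G(x)\le Cr^2/K_0$.
- With $j=k$, average $G$ over this law and use (I2). This gives $G(x)\le Cr^{2-k}/K_0$ for $|x|_\infty\ge kr$.

So for a small constant $c$, the region $\{|x|_\infty>c\ell\}$ carries at least half of $\chi$. Let $w'$ be the normalized restriction of $G$ to this region. Then
$$w'\le2G/\chi,\qquad\|w'\|_\infty\le C\ell^{-k}.$$

By (4.4), Lemma 3.2 applies to both $w$ and $w'$ with $\rho=\ell^2$. Since $d\varepsilon\le\alpha^{1/2}$ in the present case,
$$s\le C\sqrt d\,(d\varepsilon)^{24}\le\alpha^9 .$$
By Lemma 4.1, (a) and (b) hold with $B\le C$ and $L\le C\varepsilon^{-2}$.

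In both cases the Key Estimate gives $\theta\log^2(1/\theta)\ge c\alpha^5$. Since $\alpha\le1/d$, this contradicts $\theta\le\alpha^6$ once $d$ exceeds a constant depending only on $Q$. ∎

### 4.4 Large q

*Proof of Theorem 2.3.* All constants here are absolute. We first show that
$$P(0\in A,\ e_1\notin A)\le\frac{\log2}{d\beta}.\tag{4.5}$$

Let $\gamma$ be the supremum of $Z_q(X\cup\{0\})/Z_q(X)$ over finite subsets $X$ of the lexicographic past of $0$. Add sites in lexicographic order and use Lemma 3.1. This gives $Z_q(X)\le\gamma^{|X|}$ for all $X$, and $Z_q(\Lambda)=\gamma^{|\Lambda|-o(|\Lambda|)}$ for cubes. Since $Z_q(\Lambda)\ge e^{\beta e(\Lambda)}$, we have $\gamma\ge e^{d\beta}$.

Consequently, uniformly in $X\subset\Lambda$,
$$P_\Lambda(A\cap\Lambda=X)\le e^{\beta e(X)+o(|\Lambda|)}\frac{Z_q(\Lambda\setminus X)}{Z_q(\Lambda)}\le e^{-\beta(d|X|-e(X))+o(|\Lambda|)} .$$
The entropy of $A\cap\Lambda$ is at most $|\Lambda|\log2$. Moreover, $d|X|-e(X)$ counts the pairs $(x,i)$ with $x\in X$ and $x+e_i\notin X$. Taking logarithms and expectations proves (4.5).

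Now take $w=D^{*8}$. Lemma 3.2 with $k=4$ and $\ell=\rho=d$ gives $E|w(A)-\theta|\le C(d\beta)^{-1/2}$. Applying (4.5) to each of the eight steps of the walk, we get
$$\theta-\frac{8\log2}{d\beta}\le E\big[1\{0\in A\}\,w(A)\big]\le\theta^2+C(d\beta)^{-1/2}.$$
So $\theta\in[\frac14,\frac34]$ forces $d\beta\le C$.

On the other hand, condition on all edges not incident to the origin. The probability that the origin is not isolated is then at most $e^{2d\beta}/q$. Thus $\theta\ge\frac14$ forces $q\le4e^{2d\beta}$. These two requirements are incompatible for large $q$. ∎
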